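\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,booktabs}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\Mb}{\overline M}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\DT}{\mathrm{DT}}
\newcommand{\BN}{\mathrm{BN}}
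\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\ty}[1]{\mathsf{#1}}

\title[The GW/$\DT_4$ conjecture on holomorphic symplectic 4-folds]{A proof of the GW/$\mathbf{DT}_4$ conjecture\\ on holomorphic symplectic 4-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Cao, Oberdieck and Toda conjectured that the genus $0$, $1$ and $2$ Gopakumar--Vafa type invariants of a holomorphic symplectic 4-fold are given by reduced $\DT_4$ invariants of one dimensional stable sheaves. We prove this for every projective holomorphic symplectic 4-fold. In genus $1$ and $2$ the conjecture was formulated only for primitive curve classes. We find and prove the formulae for all classes, and deduce that the genus $2$ invariants are integers.
\end{abstract}
\maketitle

\subsection{Background}
Klemm and Pandharipande \cite{KP} defined Gopakumar--Vafa type invariants of Calabi--Yau 4-folds in genus $0$ and $1$. Cao--Maulik--Toda \cite{CMT} and Cao--Toda \cite{CT} proposed to recover them from $\DT_4$ invariants of one dimensional stable sheaves. Cao \cite{Cao} recently proved the genus $0$ statement for local $\PP^2$. Karpov and Thimm \cite{KT} then proved the parallel statement for stable pairs on Calabi--Yau 4-folds in general.

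On a holomorphic symplectic 4-fold all of these invariants vanish, and one has to use reduced virtual classes. Their dimension is larger by one, so curves of genus $2$ enter the theory. Cao, Oberdieck and Toda \cite{COT} defined invariants $n_{0,\beta}$, $n_{1,\beta}$, $n_{2,\beta}$ in this setting and conjectured a sheaf theoretic formula for each \cite[Conj.~0.5]{COT}. They checked the conjecture for products of $K3$ surfaces, and for $T^*\PP^2$ in degree at most $3$. Apart from some examples, they defined $n_{1,\beta}$ and $n_{2,\beta}$ only for primitive $\beta$, because multiple covers are hard to control even heuristically.

\subsection{Main result}
We show that a single M\"obius transform accounts for all multiple covers. Define the \emph{primitive part} of a reduced Gromov--Witten invariant by
\begin{equation}\label{eq:prim}
\big\langle\tau_{a_1}(\gamma_1)\cdots\tau_{a_n}(\gamma_n)\big\rangle^\circ_{g,\beta}
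=\sum_{k\beta'=\beta}\mu(k)\,k^{\,3g-3+n-\sum a_i}
\big\langle\tau_{a_1}(\gamma_1)\cdots\tau_{a_n}(\gamma_n)\big\rangle_{g,\beta'}.
\end{equation}
For arbitrary $\beta$, let $n_{g,\beta}$ be given by the formulae of \cite{COT} for primitive classes, with each Gromov--Witten invariant replaced by its primitive part (see \S\ref{sec:GV}).

\begin{theorem}(Theorems \ref{thm:0}, \ref{thm:1}, \ref{thm:2})
Let $X$ be a projective holomorphic symplectic 4-fold and $\beta$ any nonzero effective curve class. With the canonical orientation,
\begin{align*}
\langle\tau_0(\gamma_1)\cdots\tau_0(\gamma_n)\rangle^{\DT_4}_\beta&=n_{0,\beta}(\gamma_1,\dots,\gamma_n),\\
\langle\tau_1(\gamma)\rangle^{\DT_4}_\beta&=-\tfrac12\langle\tau_1(\gamma)\rangle^\circ_{0,\beta}-n_{1,\beta}(\gamma),\\
-\langle\tau_3(1)\rangle^{\DT_4}_\beta-\tfrac1{12}\langle\tau_1(c_2(X))\rangle^{\DT_4}_\beta&=n_{2,\beta}.
\end{align*}
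In particular \cite[Conj.~0.5]{COT} holds. Moreover $n_{2,\beta}\in\ZZ$.
\end{theorem}

\subsection{Outline of the proof}
A reduced invariant is an invariant of a one parameter family of Calabi--Yau 4-folds. We enlarge this family, near the curves, until all loci of curves have the expected dimension (Propositions \ref{prop:thick} and \ref{prop:strata}). This proves the genus $0$ formula.

The left side of the genus $2$ formula is the Brill--Noether class of sheaves with $H^1\neq0$. It is supported away from generic rational and elliptic curves. We use this to show that it is a universal linear combination of Gromov--Witten classes (Proposition \ref{prop:univ2}). In the reduced theory only six invariants of each class $\beta/k$ survive. Four geometries, solved in all degrees, determine their coefficients. One of them is $T^*\PP^2$, which we treat by the vanishing argument of \cite{Cao}. Genus $1$ is similar and simpler.

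\subsection{Related work}
Regluing, the graph trick and the group of enumerative problems are due to Pardon \cite{Pa}, whose method builds on that of Ionel--Parker \cite{IP}. Karpov and Thimm \cite{KT} adapted them to Calabi--Yau 4-folds, using volume preserving regluing, deformation to the normal cone and plumbing, as we do below. They found generators of Pardon's group in degrees $0,1,2$. The genus $2$ formula lies in degree $-2$, where six further kinds of curves occur. We take orientations from Karpov \cite{Ka1}; analytic virtual classes for stable pairs are constructed in \cite{Ka2}.

The exponent in \eqref{eq:prim} is the one in Oberdieck's multiple cover conjecture for varieties of $K3^{[n]}$ type \cite{Ob}. See \cite{OP} for the case of $K3$ surfaces. We do not assume these multiple cover conjectures.

\section{GW/GV/$\DT_4$ correspondences}

Let $X$ be a smooth projective 4-fold with a holomorphic symplectic form $\sigma$ and an ample class $H$. Coefficients are rational unless stated otherwise, and $c_i=c_i(T_X)$.

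\subsection{GW/GV correspondence}\label{sec:GV}
The reduced class of $\Mb_{g,n}(X,\beta)$ has dimension $2-g+n$. Integrating $\prod\psi_i^{a_i}\mathrm{ev}_i^*\gamma_i$ over it gives the invariants in \eqref{eq:prim}. For $\gamma_i\in H^*(X)$ and $\gamma\in H^4(X)$ put
\[
n_{0,\beta}(\gamma_1,\dots,\gamma_n)=\langle\tau_0(\gamma_1)\cdots\tau_0(\gamma_n)\rangle^\circ_{0,\beta},\qquad
n_{1,\beta}(\gamma)=\langle\tau_0(\gamma)\rangle^\circ_{1,\beta}+\tfrac1{24}\langle\tau_0(\gamma)\tau_0(c_2)\rangle^\circ_{0,\beta}.
\]
Let $\langle\Delta\rangle_{0,\beta}$ be the two point invariant of the diagonal. Consider the vector
\begin{equation}\label{eq:I}
I(\beta)=(I_1,\dots,I_6)=\Big(\langle\varnothing\rangle_{2,\beta},\ \langle\tau_0(c_2)\rangle_{1,\beta},\ \langle\Delta\rangle_{0,\beta},\ \langle\tau_1(c_2)\rangle_{0,\beta},\ \langle\tau_3(1)\rangle_{0,\beta},\ \langle\tau_0(c_2)^2\rangle_{0,\beta}\Big).
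\end{equation}
The exponents of its entries in \eqref{eq:prim} are $3,1,-1,-3,-5,-1$. We define
\begin{equation}\label{eq:n2}
n_{2,\beta}=I_1^\circ+\frac{I_2^\circ}{24}-\frac{I_3^\circ-I_4^\circ-I_5^\circ}{48}+\frac{I_6^\circ}{1152}.
\end{equation}
The $n_{0,\beta}$ are those of \cite{COT}. For primitive $\beta$ so are $n_{1,\beta}$ and $n_{2,\beta}$, since $\frac12(I_3-I_4-I_5)$ is their virtual number of nodal rational curves.

\subsection{GV/$\mathbf{DT_4}$ correspondence}
Let $M_\beta$ be the moduli space of one dimensional $H$-stable sheaves $F$ with $[F]=\beta$ and $\chi(F)=1$. Given an orientation, it has a reduced virtual class of dimension $2$ \cite{KiP,COT}. Normalize the universal sheaf $\FF$ so that $\det R\pi_{M*}\FF$ is trivial. Set
\[
\tau_a(\gamma)=\pi_{M*}\big(\pi_X^*\gamma\cdot\ch_{3+a}(\FF)\big),\qquad
\Big\langle\prod_i\tau_{a_i}(\gamma_i)\Big\rangle^{\DT_4}_\beta=\int_{[M_\beta]^{\red}}\prod_i\tau_{a_i}(\gamma_i).
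\]
By Grothendieck--Riemann--Roch,
\begin{equation}\label{eq:BN}
\BN_\beta:=\int_{[M_\beta]^{\red}}c_2(R\pi_{M*}\FF)=-\langle\tau_3(1)\rangle^{\DT_4}_\beta-\tfrac1{12}\langle\tau_1(c_2)\rangle^{\DT_4}_\beta .
\end{equation}
The complex $R\pi_{M*}\FF$ has rank one and lies in degrees $0,1$. So its second Chern class is the Porteous class of the locus $\{H^1(F)\ne0\}$, and lifts canonically to a class supported there.

\subsection{Main results}
The orientation is specified in \S\ref{sec:vir} and \S\ref{sec:nef}. The class $\beta\neq0$ is any effective class.

\begin{theorem}\label{thm:0}
We have $\langle\tau_0(\gamma_1)\cdots\tau_0(\gamma_n)\rangle^{\DT_4}_\beta=n_{0,\beta}(\gamma_1,\dots,\gamma_n)$.
\end{theorem}
\begin{theorem}\label{thm:1}
For $\gamma\in H^4(X)$ we have $\langle\tau_1(\gamma)\rangle^{\DT_4}_\beta=-\frac12\langle\tau_1(\gamma)\rangle^\circ_{0,\beta}-n_{1,\beta}(\gamma)$.
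\end{theorem}
\begin{theorem}\label{thm:2}
We have $\BN_\beta=n_{2,\beta}$, and this number is an integer.
\end{theorem}

\section{Proof of Theorem \ref{thm:0}}

\subsection{Virtual classes in analytic families}\label{sec:vir}
A \emph{family} is a separated holomorphic submersion $\cX\to B$ of relative dimension $4$, not necessarily proper, with a relative holomorphic volume form $\Omega$ and a degree function. The latter is an additive, locally constant function from nonzero compact effective 1-cycles in the fibres to $\ZZ_{>0}$. The base $B$ is a complex manifold unless stated otherwise.

Fix $d$. Let $Z$ be the space of cycles of degree $d$ with connected support, and let $\cU\to Z$ be the family of supports. Write $e(z)$ for the degree of the support of $z$. The loci $Z^{\leqslant e}=\{e(z)\leqslant e\}$ are closed. An analytic set, or a Borel--Moore class, has \emph{index} $\delta$ if its complex dimension is $\dim B+\delta$. We push all virtual classes forward to cycle spaces, and write $k_*$ for pushforward by $z\mapsto kz$. The relative class $[\Mb_g]^{\vir}$ of stable maps has index $1-g$ and commutes with base change \cite{Pa,KT}.

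Let $M$ be the relative moduli space of stable sheaves with $\chi=1$. It is open in the analytic moduli space of simple sheaves \cite{FL}. We use it only over Stein open subsets of $Z$ on which the degree is proportional to the intersection number with an effective divisor. This holds near any given cycle (use small balls transverse to its components), and in Corollary \ref{cor:graph} below. The divisor is then ample on the curves. A stable sheaf is killed by the $d$-th power of the ideal of its support. Embedding the thickened curves in projective space, we see that the reduction of $M$ is projective over $Z$.

Hence, near any compact set, the obstruction theory of $M/B$ given by the Atiyah class \cite{BuF} has a self-dual resolution $A\to V\to A^\vee$, as in \cite[\S4]{OT1}. The intrinsic normal cone gives a cone $\mathfrak c\subset V$. The next lemma is an analytic form of Park's isotropy criterion \cite{Pk2}.

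\begin{lemma}\label{lem:iso}
The quadratic form of $V$ vanishes at every point of $\mathfrak c$.
\end{lemma}
\begin{proof}
Points of $\mathfrak c$ are curvilinear obstructions \cite[Prop.~4.7]{BF}. So take a family over a disc and a flat deformation of $F$ over $\CC[t]/t^n$, with obstruction $o\in\Ext^2(F,F)$. We must show that $\int\operatorname{tr}(o^2)\,\Omega_0=0$.

Trivialize the family smoothly over a neighbourhood $U$ of the support with $H^4(U)=0$, and work modulo $t^{2n+1}$. Represent the deformation by a $(0,*)$-superconnection $\mathbb A''$ on a graded bundle, flat modulo $t^n$ \cite{Blo}. Its degree zero part is exact off the support. So after a gauge transformation, $\mathbb A''$ agrees outside a compact set with the $(0,*)$-part of a flat superconnection. Extend the latter to a superconnection $\mathbb A$ on $U$ whose $(0,*)$-part is $\mathbb A''$ modulo $t^n$.

The $(0,*)$-part of $\mathbb A^2$ is $t^n\omega$, where $\omega|_{t=0}$ represents $\pm o$. Therefore
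\[
t^{2n}\int\operatorname{tr}(o^2)\,\Omega_0=\pm\int_U\operatorname{str}(\mathbb A^4)\wedge\Omega_t .
\]
The form $\operatorname{str}(\mathbb A^4)$ is closed with compact support, and $\Omega_t$ is exact. So the right side is zero.
\end{proof}

For orientations we use the following theorem of Karpov \cite[Thm.~1.1, \S5, and proof of Thm.~1.3]{Ka1}. Every compact curve in an analytic Calabi--Yau 4-fold has arbitrarily small neighbourhoods on which compactly supported perfect complexes with $c_2-c_1^2=0$ are canonically oriented, compatibly with open embeddings and in families. This orients the real form $V_{\mathbb R}$ of $V$.

An isotropic vector vanishes if its real part does. So capping $[\mathfrak c]$ with the Thom class of $V_{\mathbb R}$ gives an integral class $[M]^{\vir}$ of index $1$. In the algebraic case it is the Oh--Thomas class \cite{OT2}. It is independent of the resolution and commutes with base change. The proofs of these two facts in \cite[\S4]{OT1} and \cite[\S1]{Pk1} use only homotopies of resolutions, isotropic reduction and deformation to the normal cone, and apply here unchanged.

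\subsection{Reduced classes}
A \emph{reduced geometry} is one of the following 4-folds $X$, with the indicated deformation over a disc $B$ with coordinate $t$.
\begin{enumerate}
\item[(a)] A projective holomorphic symplectic 4-fold, deformed in the direction $\xi=\sigma^{-1}(H)\in H^1(T_X)$. This is possible since deformations of $X$ are unobstructed.
\item[(b)] $T^*\PP^2$, deformed to twisted cotangent bundles.
\item[(c)] The relative cotangent bundle of $\PP(L\oplus L^{-1})\to A$, where $L$ is an ample line bundle on an abelian surface $A$. It is deformed in the same way.
\end{enumerate}

\begin{lemma}\label{lem:red}
Near $t=0$ the moduli spaces of $\cX/B$ are those of $X$. In cases (a) and (b) their virtual classes are the reduced classes. In all cases, the virtual class of tuples of two or more nonconstant stable maps to the same fibre is zero, with or without incidence conditions.
\end{lemma}
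\begin{proof}
The symplectic form extends to a closed relative form $\sigma_t$ (in case (c), locally over $A$). For effective $\beta\ne0$, the period $\int_\beta\sigma_t$ has a simple zero at $t=0$. A flat deformation of a curve or sheaf over an Artinian base forces this period to vanish on the base \cite{Bl}. So $t=0$ on the moduli spaces.

The relative cone is therefore $\mathfrak c_0\oplus\CC\kappa$. Here $\mathfrak c_0$ is the cone for $X$, and $\kappa$ is the nowhere vanishing obstruction to deforming along $\partial_t$. For stable maps, dividing by $\kappa$ gives the reduced class \cite{MP}. For sheaves, Lemma \ref{lem:iso} shows that $\kappa$ is isotropic and $\mathfrak c_0\subset\kappa^\perp$. As $V_{\mathbb R}\cong(\kappa^\perp/\kappa)_{\mathbb R}\oplus\CC\kappa$, our class is that of $\mathfrak c_0$ in $\kappa^\perp/\kappa$. This is the reduced class of \cite{KiP}.

The class of tuples is obtained by Gysin pullback along the diagonal of $B\times B$. The product of the moduli spaces already lies over this diagonal, whose normal bundle is trivial. So the class is zero.
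\end{proof}

\subsection{Generic families}
Let $z\in Z$ have support $Y\subset X=\cX_b$. Let $\cV$ be the sheaf of divergence free vector fields on $X$. The cohomology on $Y$ of a sheaf on $X$ means that of its germ along $Y$. We call the family \emph{generic} at $z$ if $H^1(Y,\cV)$ is spanned by the Kodaira--Spencer image of $T_bB$ and the image of $H^1(Y,\cV\cap\cI_Y^2T_X)$. A \emph{chart} is a family with an open subset of its cycle space, again written $Z$, on which it is generic.

\begin{proposition}\label{prop:thick}
Let $Z'\subset Z$ be a Stein analytic subspace which embeds in $B$. Let $K\subset Z'$ be compact, and let $\cC\subset\cX$ be the union of the cycles in $Z'$. Suppose a divisor $D$, defined near $\cC$, meets every component of these cycles in a nonempty finite set. Then a neighbourhood of $\cC|_K$ extends to a family over an open subset of $B\times\CC^r$ which is generic near $K$.
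\end{proposition}
\begin{proof}
Let $k$ bound the multiplicities of the cycles in $K$ at all their points. Put $\mathcal Q=\Omega^2_{\cX/B}/\cI_\cC^{3k}$, and let $\pi$ be the projection to $B$. As $D$ is relatively ample on $\cC$, we have $R^1\pi_*\mathcal Q(mD)=0$ near $K$ for large $m$. So $R^1\pi_*\mathcal Q$ is generated by classes of principal parts along $D$.

The space $\cC\cap D$ is Stein, so it has a Stein neighbourhood \cite{Siu}. By Cartan's theorems, finitely many sections $\eta_1,\dots,\eta_r$ of $\Omega^2_{\cX/B}(mD)$ on this neighbourhood give generators near $K$. Define vector fields $v_i$ by $\iota_{v_i}\Omega=\mathrm d\eta_i$. Cut a small neighbourhood of $\cC|_K$ along the boundary of a thin tube around $D$, and reglue it by the time one flow of $\sum t_iv_i$ for small $t\in\CC^r$. This preserves $\Omega$. The Kodaira--Spencer cocycle of $\partial/\partial t_i$ is $\mathrm d\eta_{i,t}$, where $\eta_{i,t}$ is the average of the pullbacks of $\eta_i$ under the flow.

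Let $\mathcal J$ be the ideal of $\cU$ in $\cX\times_BZ$ for the new family. We claim that $\cI_Y^k\subset\mathcal J|_z$ for $z\in K$. Choose a local projection $x$ to a disc, over which nearby cycles are finite of degree $k'\leqslant k$. For a local function $f$, form $\prod_j(f(y)-f(y_j))$, where $y_j$ runs over the points of the cycle above $x(y)$. This function lies in $\mathcal J$. If $f$ vanishes on $Y$, it restricts to $f^{k'}$ at $z$. The claim follows by polarization.

Thus the $\eta_{i,t}$ generate the coherent sheaf $R^1\pi_*(\Omega^2/\mathcal J^3)$ on the new cycle space at $K$, and so near $K$. Since $R^1$ commutes with base change for curves, they span $H^1(Y,\Omega^2/\cI_Y^3)$ for every nearby support $Y$. Finally, $\mathrm d\colon H^1(Y,\Omega^2)\to H^1(Y,\cV)$ is onto, because $H^2(Y,\Omega^2_{\rm closed})\cong H^3(Y,\Omega^1_{\rm closed})=0$. It takes $\cI_Y^3\Omega^2$ into $\cI_Y^2T_X$, so the family is generic.
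\end{proof}

This applies in particular to a single cycle in any family.

\begin{corollary}\label{cor:graph}
Suppose $Z$ is the cycle space of a quasi-projective algebraic subfamily, with degree given by an ample class. Then any compactly supported class on $Z$ or $\cU$ can be replaced by one on a chart, without changing its pairing with any class that commutes with base change and open restriction.
\end{corollary}
\begin{proof}
Embed $Z$ as a closed subset of a smooth quasi-projective variety $P$. Let $P'\to P$ be an affine bundle with affine total space (Jouanolou's device), and choose a continuous section. Pull the family back to $B\times P'$, and multiply the class by the Thom class of the graph of $Z\to P'$. Its support is now arbitrarily close to a compact subset $K$ of the affine variety $Z'=Z\times_PP'$, which embeds in $B\times P'$.

A general hypersurface of large degree in the algebraic subfamily contains no curve of degree at most $d$. Near the Stein set in which it meets $\cC$, it extends to the whole family by a holomorphic retraction. Apply Proposition \ref{prop:thick} and multiply by the Thom class of $0\in\CC^r$. By \cite{Siu} the chart may be taken Stein.
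\end{proof}

Call an immersed rational curve \emph{balanced} if its normal bundle is $\OO\oplus\OO(-1)^{2}$. Its deformations in $X$ sweep out an immersed surface. We name the following types of nodal curves.
\begin{center}
\begin{tabular}{rll}
\toprule
index&type&curve\\
\midrule
$1$&$\ty R$&smooth, rational and balanced\\
$0$&$\ty{RR}$&two curves of type $\ty R$ with one node, at which their surfaces are transverse\\
$0$&$\ty E$&smooth elliptic, with semistable normal bundle\\
$-1$&$\ty{RRR}$&a chain of three smooth rational curves\\
$-1$&$\ty{RR}'$&as $\ty{RR}$, but the tangent planes of the surfaces meet in a line\\
$-1$&$\ty{ER}$&a smooth elliptic and a smooth rational curve, with one node\\
$-1$&$\ty R'$&smooth rational, with normal bundle $\OO^2\oplus\OO(-2)$\\
$-1$&$\ty N$&irreducible, rational and balanced, with one node\\
$-1$&$\ty G$&smooth of genus $2$\\
\bottomrule
\end{tabular}
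\end{center}
The \emph{first order data} of a nodal curve $Y\subset X$ consist of its normalization $\widetilde Y$, the normal bundle $N$ of $\widetilde Y\to X$ with $\det N\cong\omega_{\widetilde Y}$, and the tangent space of $X$ at each node. The last comes with its two tangent lines and its two projections to $N$.

\begin{proposition}\label{prop:strata}
In a chart, the cycles whose support has a given type, with given degrees and multiplicities of components, form a manifold of the stated index. All other cycles form a set of index at most $-2$.
\end{proposition}
\begin{proof}
Let $f\colon Y'\to Y$ be finite and birational, with $Y'$ reduced. The group $H^1(Y',f^*T_X)$ is spanned by cocycles on small annuli in the smooth part of $Y$. A vector field along such an annulus extends to a divergence free field. So $T_bB$ surjects onto $H^1(Y',f^*T_X)$. Hence, as $Y'$ varies equisingularly, these maps form a manifold of the expected dimension.

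Take for $Y'$ the seminormalization. If it has arithmetic genus $p$ and singular points with $r_j$ branches, the index is
\[1-p-\sum_j(2r_j-3).\]
If a branch of $Y$ is singular, or two branches are tangent, then $f$ factors through a further pinching of $Y'$. This imposes four conditions and has at most one parameter. So in index at least $-1$, the curve $Y$ is nodal and $p+\#\{\text{nodes}\}\leqslant2$.

An infinitesimal deformation of first order data is a regluing of $(\widetilde Y,N)$ over annuli, and again extends to divergence free fields. So each nodal stratum is submersive over the stack of first order data. In that stack, the splitting type $\OO^2\oplus\OO(-2)$ has codimension $2$. The other unbalanced types, and the unstable bundles on an elliptic curve, have codimension at least $3$. Two planes in $\CC^4$ meet in a line in codimension $1$, and coincide in codimension $4$. This gives the table.
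\end{proof}

\subsection{Rational and elliptic curves}\label{sec:nef}
Let $Z^0$ be the locus of cycles with support of type $\ty R$ or $\ty{RR}$, and $Z^1$ that with support of type $\ty E$. Put $Z^c=Z\setminus(Z^0\cup Z^1)$. On a chart, $Z^c$ has index at most $-1$.

\begin{lemma}\label{lem:nef}
The following hold for every family, over any analytic base.
\begin{enumerate}
\item Let $u\colon C\to Y$ be a stable map onto a curve of type $\ty R$, $\ty{RR}$ or $\ty E$. In the first two cases put $Y'=Y$. In the third let $Y'\to Y$ be the largest \'etale cover through which $u$ factors. Then every deformation of $C\to X$ factors uniquely through a deformation of $Y'\to X$.
\item The loci $Z^0$ and $Z^1$ are open, and $e(z)$ is locally constant on $Z^0$.
\item A stable sheaf $F$ with $\chi(F)=1$ over $Z^0\cup Z^1$ has $H^1(F)=0$. Over $Z^0$ we have $F=\OO_Y$.
\end{enumerate}
\end{lemma}
\begin{proof}
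In type $\ty{RR}$, transversality gives $H^1(N_Y)=0$, and $N_Y$ restricts to $\OO^2\oplus\OO(-1)$ on each component. So $N_Y^\vee$ is globally generated in both rational types.

(1) Let $N'$ be the normal bundle of $Y'\to X$, and regard $u$ as a map to $Y'$. It suffices to show that pullback to $C$ is bijective on $H^0(N')$ and injective on $H^1(N')$. This amounts to $H^0(N'\otimes Q)=0$ for $Q=u_*\OO_C/\OO_{Y'}$. In the rational cases $H^0(Q)=0$, and $N'$ is a subbundle of a trivial bundle. In the elliptic case $N'$ is an iterated extension of line bundles of degree zero. The vanishing holds for each of them, because $\operatorname{Pic}^0(Y')\to\operatorname{Pic}^0(C)$ is injective.

(2) Along an arc of cycles, take maps from connected nodal curves onto the supports, and apply (1) to their stable limit. In the rational cases the supports are deformations of $Y$. These have type $\ty R$ or $\ty{RR}$.

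In the elliptic case the supports are images of immersed elliptic curves with semistable normal bundle. If such an image were singular, we could glue two points of its normalization over a singular point. By (1) the map from the glued curve would factor through a smooth curve birational to the image, which is impossible.

(3) Let $Y''$ be a subscheme supported on $Y$. The graded pieces of the $\cI_Y$-adic filtration of $\OO_{Y''}$ are quotients of the bundles $\operatorname{Sym}^jN_Y^\vee$. So they have $\chi\geqslant0$, and in the rational cases the nonzero ones have $\chi\geqslant1$.

If $H^1(F)\ne0$, then the dual sheaf $\mathcal Ext^3(F,\OO_X)$ has a section. This sheaf is stable with $\chi=-1$, so the image $\OO_{Y''}$ of the section has $\chi<0$, a contradiction. In the rational cases, the image $\OO_{Y''}$ of a nonzero section of $F$ has $\chi\geqslant1$. By stability it equals $F$, and $\chi(F)=1$ forces $Y''=Y$.
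\end{proof}

A \emph{linear model} of first order data is obtained from a neighbourhood of the zero section of $N$ by gluing small balls at the two preimages of each node, preserving the volume form and the given tangent data.

\begin{lemma}\label{lem:plumb}
The germ of $(X,\Omega)$ along a nodal curve can be deformed holomorphically to any linear model of its first order data, keeping these data fixed. This can also be done in piecewise analytic families. In particular, any two germs of the same type are joined by a chain of holomorphic families of that type.
\end{lemma}
\begin{proof}
Pull $X$ back to a neighbourhood $\widetilde U$ of $\widetilde Y$. Deformation to the normal cone gives germs $\widetilde U_s$ with volume forms $s^{-3}\Omega$. Let $p$ lie over a node $x$. Consider coordinates $(\widetilde U_s,p)\to(T_xX,0)$ whose derivative induces the identity on $T_p\widetilde Y$ and on $N_p$. They form a convex set, and Moser's argument makes them volume preserving in a canonical way. So we may choose them to depend on $s$, with prescribed values at $s=0,1$. Gluing small balls by these coordinates gives the deformation. The last assertion follows because the first order data of each type form an irreducible stack.
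\end{proof}

For $F=\OO_Y$ over $Z^0$ we have $\dim\Ext^1(F,F)=1$. As $\chi(F,F)=0$, we get $\Ext^2(F,F)=0$. So $[M]^{\vir}$ is, up to sign, the fundamental class of the locus of reduced cycles in $Z^0$. By Lemma \ref{lem:plumb} the sign is the same in all families. We multiply Karpov's orientation by this sign and call the result \emph{canonical}.

\begin{proof}[Proof of Theorem \ref{thm:0}]
We claim that on any chart
\begin{equation}\label{eq:g0}
[\Mb_0]^{\vir}=\sum_{k\geqslant1}k^{-3}\,k_*[M]^{\vir}.
\end{equation}
Both sides have index $1$. By Proposition \ref{prop:strata} it is enough to compare their multiplicities at cycles $kY$ with $Y$ of type $\ty R$. On the right the multiplicity is $k^{-3}$ by Lemma \ref{lem:nef}(3). On the left it is $k^{-3}$ by Lemma \ref{lem:nef}(1) and the Aspinwall--Morrison formula \cite{Vo}.

By Corollary \ref{cor:graph}, \eqref{eq:g0} holds for every reduced geometry. In both theories $\tau_0(\gamma)$ is pulled back from the cycle space, where $z\mapsto kz$ multiplies it by $k$. Lemma \ref{lem:red} and M\"obius inversion give the theorem.
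\end{proof}

\section{Universal formulae}

\subsection{Enumerative problems and tests}
Let $W\subset Z$ be a locally closed locus defined by a condition on the germ of the fibre along the cycle. Following \cite[\S3]{Pa} and \cite[\S3]{KT}, put
\[
\cG(W)=\varinjlim_{\cX\to B}H_c^{-2}(W/B).
\]
Here $B$ runs over finite simplicial complexes, and families are holomorphic over their complexifications. The group $H^*_c(W/B)$ is the homology of $B$ with coefficients in compactly supported cochains on the fibres. The transition maps come from base changes and open embeddings. We use the following formal properties, for which the degree function is simply carried along.
\begin{enumerate}
\item[(P1)] A family over a complex manifold $B$ gives a map $H_c^{2\dim B-2}(W)\to\cG(W)$.
\item[(P2)] For $W'\subset W$ closed, $\cG(W\setminus W')\to\cG(W)\to\cG(W')$ is exact. (Disjoint unions and mapping cylinders make the colimit directed.)
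\item[(P3)] Relative virtual classes of stable maps exist as bivariant classes over any analytic base, with the usual functoriality. So a class of index $-1$ built from them, and supported on $W$, is a linear functional on $\cG(W)$.
\end{enumerate}

Consider tuples $(u_i)$ of nonconstant stable maps of fixed genera and degrees, attached to each other in a chain. Fix multiplicities $m_i\geqslant1$ and map this moduli space to $Z$ by $\sum m_i[u_i]$. A \emph{test} is the pushforward of its virtual class capped with one of the following classes, where $\pi$ is the universal curve.
\begin{center}
\begin{tabular}{lll}
\toprule
type&genera&class\\
\midrule
$\ty R$&$0$&$(\pi_*c_2)^2$, $\pi_*(\psi c_2)$ or $\pi_*\psi^3$\\
$\ty{RR}$&$(0,0)$&$\psi$ at the node, or $\pi_*c_2$, on either factor\\
$\ty E$&$1$&$\pi_*c_2$\\
$\ty{RRR}$, $\ty{ER}$, $\ty G$&$(0,0,0)$, $(1,0)$, $2$&$1$\\
$\ty{RR}'$, $\ty R'$&$(0,0)$, $0$&the Porteous class of nonzero obstruction spaces\\
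$\ty N$&$0$&the double point class\\
\bottomrule
\end{tabular}
\end{center}
The Porteous classes are supported where the obstruction space relative to $B$ is nonzero. The double point class is the pushforward from $\Mb_{0,2}$ of the part of $\mathrm{ev}^*\Delta$ residual to the divisor where the two markings collide \cite[\S\S9.2, 17.6]{Fu}. It is supported on maps which are not embeddings of a smooth curve. Forgetting supports, it is the pushforward of $\mathrm{ev}^*\Delta$ minus $\pi_*(c_3+\psi c_2+\psi^3)$.

A \emph{labelled type} is a type together with degrees and multiplicities of the components. There are finitely many in degree $d$. Each defines a stratum of $Z$, and has its own tests.

\subsection{The rational and elliptic loci}
Order the strata of $Z^0$ by increasing $e(z)$, with $\ty{RR}$ before $\ty R$ when $e(z)$ is equal. Initial segments are closed in $Z^0$.

\begin{lemma}\label{lem:rat}
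Let $W\subset Z^0$ be an initial segment. Every linear functional on $\cG(W)$ is a combination of the tests of the strata of $W$.
\end{lemma}
\begin{proof}
Let $S$ be the last stratum, of index $\delta$. Its curves are unobstructed, so $S\to B$ is a submersion of relative dimension $\delta$ in every family. Thus $H_c^{-2}(S/B)=H_{2\delta+2}(S)$. A functional on $\cG(S)$ is therefore determined by a characteristic class, of degree $2\delta+2$, of families of germs along curves of this type. By Lemma \ref{lem:plumb} this class depends only on the first order data.

In type $\ty R$ the structure group reduces, up to isogeny, to $\mathrm{SL}_2\times\mathrm{GL}_2$. The curve is $\PP(V_1)$, and $N=(V_2\otimes\OO(-1))\oplus\det V_2^{-1}$. Put $v=c_2(V_1)$ and $w_i=c_i(V_2)$. Then
\[
\pi_*c_2=w_1,\qquad \pi_*\psi^3=8v,\qquad \pi_*(\psi c_2)=-2(3v-w_1^2+w_2).
\]
So the three tests span the characteristic classes of degree $4$.

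In type $\ty{RR}$, after ordering the components, the structure group reduces to a torus. Its characters are generated by the two tangent lines at the node and the two lines $H^0(N_i)$. Their Chern classes are $-\psi_i$ and $-\pi_{i*}c_2$, so the tests span in degree $2$.

The tests of $S$ vanish on later strata. Subtract a combination of them so that the functional vanishes on $\cG(S)$. By (P2) it then comes from a functional on $\cG(W\setminus S)$, and we conclude by induction.
\end{proof}

Write $\sigma_j(n)=\sum_{k\mid n}k^j$.

\begin{lemma}\label{lem:ell}
On $Z^1$, in every family,
\[
[\Mb_2]^{\vir}=\sum_{k\geqslant1}a_k\,k_*\big(\pi_*c_2\cap[\Mb_1]^{\vir}\big),\qquad\text{where}\quad \sum_{k\mid n}a_k\,\sigma_1(n/k)=-\frac{\sigma_3(n)}{24}.
\]
\end{lemma}
\begin{proof}
Over $Z^1$, the space $\Mb_1$ parametrizes \'etale covers $Y'$ of the supports. By Lemma \ref{lem:nef}(1), $\Mb_2$ is the space of genus $2$ maps $u\colon C\to Y'$, relative to $\Mb_1$, which factor through no further \'etale cover. The two obstruction theories differ by the rank $3$ bundle
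\[\mathrm{Ob}=H^1(C,u^*N')/H^1(Y',N').\]
Push its Euler class forward to $\Mb_1$ from the locus $\deg u=k$. This gives a class of degree $2$, pulled back from the stack of genus one curves with a rank $3$ bundle of determinant $\omega$. The stack of genus one curves has $H^2=0$, so by \cite{AB} the class is $a_k\,\pi_*c_2$ for a constant $a_k$.

To find $a_k$, fix an elliptic curve $E$. Take $N=\OO\oplus P\oplus P^{-1}$, where $P$ is the Poincar\'e bundle on $E\times\operatorname{Pic}^0(E)$. Let $p$ and $x$ be the point classes of the two factors, so that $\ch_2(N)=-2px$ and $\pi_*c_2=2x$. Summing over \'etale covers, the integral of $e(\mathrm{Ob})$ over $\Mb_2(E,n)\times\operatorname{Pic}^0(E)$ is $2\sum_{k\mid n}a_k\sigma_1(n/k)$.

The summand of $\mathrm{Ob}$ coming from $\OO$ is a line bundle with $c_1=-\lambda_1$. By Grothendieck--Riemann--Roch, the coefficient of $x$ in $c_2$ of the other summand is $\pi_*(\psi\,u^*p)$ plus a multiple of $\lambda_1$. The Hodge bundle has a trivial subbundle, so $\lambda_1^2=2\lambda_2=0$. Hence the integral is $-\langle\lambda_1\tau_1(p)\rangle^E_{2,n}$. It is known that $\langle\lambda_1\tau_1(p)\rangle^E_{2,n}=\sigma_3(n)/12$ \cite{Pix}.
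\end{proof}

\subsection{The remaining locus}
For each $e$ define loci $W_1\subset\dots\subset W_5$ by adding to $Z^{\leqslant e-1}$ the following cycles with $e(z)=e$.
\begin{center}
\begin{tabular}{lll}
\toprule
&support&new types of index $-1$\\
\midrule
$W_1$&at least three components&$\ty{RRR}$\\
$W_2$&as in $W_1$, or two rational components and not of type $\ty{RR}$&$\ty{RR}'$\\
$W_3$&reducible&$\ty{ER}$\\
$W_4$&reducible, or rational and not of type $\ty R$&$\ty R'$, $\ty N$\\
$W_5$&arbitrary&$\ty G$\\
\bottomrule
\end{tabular}
\end{center}
These loci are closed. Indeed, when $e(z)$ is fixed, specialization cannot decrease the number of components and preserves their rationality, while $Z^0$ is open. As $e$ varies they form a finite filtration of $Z$, whose terms we call \emph{steps}. Each stratum in the last column is open in the step where it appears.

On a chart, $H_c^{2\dim B-2}(Z^c)$ has a basis of \emph{point classes}, one for each irreducible component of index $-1$. Let $\cP$ be the colimit of these groups over charts. Choose one point class $p_\tau$ for each labelled type $\tau$ of index $-1$.

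\begin{lemma}\label{lem:points}
The classes $p_\tau$ span $\cP$.
\end{lemma}
\begin{proof}
We show that two point classes of type $\tau$ agree modulo point classes of later steps. The lemma follows by descending induction.

The stratum of $\tau$ is open in its step, and is cut out transversally in every chart. So, modulo later steps, its point class is constant along connected components of the stratum and is preserved by maps of charts.

Any two charts through the same germ $(X,Y)$ are locally pulled back from a third. To see this, cover $Y$ by two Stein compact sets meeting in annuli. Near each set both families are trivial, and by Moser's argument so are their volume forms. So the families are given by gluing maps $g(b)$ and $g'(b')$ near the annuli. Glue by $g(b)g'(b')$ over $B\times B'$ and apply Proposition \ref{prop:thick}.

Thus the class modulo later steps depends only on the germ. It is locally constant in holomorphic families of germs of type $\tau$, because such a family is locally pulled back from a chart. Lemma \ref{lem:plumb} finishes the proof.
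\end{proof}

By Lemma \ref{lem:nef}(3), the class $\BN=c_2(R\pi_{M*}\FF)\cap[M]^{\vir}$ is canonically supported on $Z^c$. On a chart it is therefore a cycle of top dimension in $Z^c$, determined locally. It commutes with base change, so it defines a functional on $\cP$.

\begin{proposition}\label{prop:univ2}
On every chart, $\BN$ is a linear combination of tests, with coefficients depending only on $d$.
\end{proposition}
\begin{proof}
Let $\alpha$ be a finite sum of classes in the groups $H_c^{2\dim B-2}(Z)$ of various charts. Suppose all tests vanish on $\alpha$. There are finitely many tests, so it is enough to show that $\BN(\alpha)=0$.

Write $\alpha|_{Z^c}=\sum x_\tau p_\tau$ in $\cP$. We show that every $x_\tau$ is zero. If not, let $W$ be the first step containing a type $\tau$ with $x_\tau\neq0$. The strata $\tau'$ appearing at this step are open in $W$, so the $p_{\tau'}$ define elements of $\cG(W)$. By (P2),
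\begin{equation}\label{eq:diff}
\alpha|_W-\sum_{\tau'}x_{\tau'}p_{\tau'}\quad\text{comes from}\quad\cG(W\cap Z^0)\oplus\cG(W\cap Z^1).
\end{equation}

The test $\Theta$ of type $\tau$ is supported on $W$. We correct it in two stages. First, $\Theta$ vanishes on $Z^1$ unless $\tau$ has type $\ty G$, since in the other cases it involves a rational curve. In type $\ty G$ we subtract tests of type $\ty E$, using Lemma \ref{lem:ell}, so that it vanishes there. Second, by Lemma \ref{lem:rat} we subtract tests of types $\ty R$ and $\ty{RR}$ so that it also vanishes on $W\cap Z^0$. Call the result $\Theta'$. The subtracted tests are supported on $W$, away from the strata $\tau'$. So \eqref{eq:diff} gives
\[
0=\Theta'(\alpha)=\sum_{\tau'}x_{\tau'}\,\Theta(p_{\tau'}).
\]

The support of $\Theta$ does not meet the strata $\tau'\neq\tau$ of this step. Near the stratum $\tau$ in a chart, the moduli space defining $\Theta$ is smooth of the expected dimension, by the proof of Proposition \ref{prop:strata}. The Porteous or double point locus, if there is one, also has the expected dimension. Hence $\Theta(p_\tau)>0$, and $x_\tau=0$. This is a contradiction.
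\end{proof}

\subsection{Application to reduced geometries}
For $\gamma\in H^4(X)$ put
\[
J(\beta,\gamma)=\big(\langle\tau_1(\gamma)\rangle_{0,\beta},\ \langle\tau_0(\gamma)\rangle_{1,\beta},\ \langle\tau_0(\gamma)\tau_0(c_2)\rangle_{0,\beta}\big).
\]

\begin{proposition}\label{prop:linear}
There are vectors $b_k\in\QQ^6$ and $b'_k\in\QQ^3$, depending only on $k$ and $d$, such that for every reduced geometry and every class $\beta$ of degree $d$,
\[
\BN_\beta=\sum_{k\beta'=\beta}b_k\cdot I(\beta'),\qquad
\langle\tau_1(\gamma)\rangle^{\DT_4}_\beta=\sum_{k\beta'=\beta}b'_k\cdot J(\beta',\gamma).
\]
\end{proposition}
\begin{proof}
Apply Corollary \ref{cor:graph} and Proposition \ref{prop:univ2} to the characteristic function of the cycles of class $\beta$. Tests involving two or more maps vanish by Lemma \ref{lem:red}, and so do boundary classes on $\Mb_0$. Also $c_1=c_3=0$. The tests of types $\ty G$, $\ty E$, $\ty N$ and $\ty R$ give $I_1$, $I_2$, $I_3-I_4-I_5$ and $I_4,I_5,I_6$ respectively. By Grothendieck--Riemann--Roch \cite{FP}, the class in the test of type $\ty R'$ is a universal combination of those of type $\ty R$, of $\pi_*c_3$ and of boundary classes. This proves the first formula.

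For the second, the localized Chern character $\ch_4(\FF)$ and the class $[M]^{\vir}$ define a class $\Phi$ of index $1$ on $\cU$. Its pairing with $\gamma$ is $\langle\tau_1(\gamma)\rangle^{\DT_4}$. Let $Z^1_*\subset Z^1$ be the open locus where the normal bundle has no Jordan--H\"older factor that is torsion of order at most $d$. On a chart, the complement of $Z^0\cup Z^1_*$ has index at most $-1$. So a class of index $1$ on $\cU$ is determined by its restriction over $Z^0\cup Z^1_*$.

Over $Z^1_*$ the curves and their \'etale covers are rigid and unobstructed. Let $\cU_m$ be the part of $\cU$ over cycles of multiplicity $m$. Then $\Phi=\sum\phi_m[\cU_m]$, where the $\phi_m$ are universal constants by Lemma \ref{lem:plumb}. Likewise $[\Mb_{1,1}]^{\vir}=\sum\sigma_1(m)[\cU_m]$. So here $\Phi$ is a universal combination of the classes $k_*[\Mb_{1,1}]^{\vir}$. Subtract this combination.

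Over $Z^0$ we have $\FF=\OO_{\cU}$ on reduced cycles, and there are no other sheaves. So $\Phi$ is $-\frac12\psi\cap[\Mb_{0,1}]$ on the reduced cycles and zero elsewhere. This expression makes sense over simplicial bases. The proof of Lemma \ref{lem:rat} applies to it, with $H^2_c(\cU/B)$ in place of $H_c^{-2}(Z/B)$. Over type $\ty R$ we need the characteristic classes of degree $2$ of a pointed curve, which are spanned by $\psi$ and $\pi_*c_2$. Over type $\ty{RR}$ we need only the fundamental classes of the two components.

Thus $\Phi$ is a universal combination of the images under the maps $k_*$ of
\[
\psi\cap[\Mb_{0,1}]^{\vir},\qquad[\Mb_{1,1}]^{\vir},\qquad\pi_*c_2\cap[\Mb_{0,1}]^{\vir},
\]
and of classes of pairs of rational maps with one marking. The latter vanish by Lemma \ref{lem:red}.
\end{proof}

\section{Proof of Theorems \ref{thm:1} and \ref{thm:2}}

We verify the theorems for all multiples of certain primitive classes $\beta_0$. We use the relation
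\begin{equation}\label{eq:psi}
\psi=\frac{\pi_*H^2}{(H\cdot\beta)^2}-\frac{2\,\mathrm{ev}^*H}{H\cdot\beta}
\end{equation}
on $\Mb_{0,1}(X,\beta)$. It holds modulo boundary divisors \cite{Pan}, and these contribute nothing by Lemma \ref{lem:red}. It expresses one point descendents through primary invariants. By homogeneity the same expressions hold for primitive parts.

\subsection{The cotangent bundle of $\PP^2$}\label{sec:P2}
Let $H$ be the hyperplane class and $\beta_0$ the class of a line. Label classes by their degree $n$.

\begin{lemma}
All reduced $\DT_4$ invariants of $T^*\PP^2$ vanish for $n\geqslant3$.
\end{lemma}
\begin{proof}
Stable sheaves are scheme theoretically supported on $\PP^2$ \cite[\S6]{COT}. The torus $T=(\CC^*)^2$ of $\PP^2$ preserves the symplectic form. For a fixed sheaf $F$, let $P_i$ be the character of its derived fibre, on $\PP^2$, at the $i$-th fixed point. The normal bundle of $\PP^2$ is its cotangent bundle, so the denominators in the localization formula cancel:
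\[
\chi_X(F,F)=\sum_j(-1)^j\chi_{\PP^2}(F,F\otimes\Omega^j)=\sum_{i=0}^2P_i^\vee P_i.
\]
The fixed component through $F$ therefore has reduced virtual dimension $2-\frac12\sum_i\|P_i\|^2$, where $\|P\|^2$ is the sum of the squares of the coefficients. By virtual localization \cite{OT1}, it contributes only if this dimension is nonnegative.

We now argue as in \cite[\S2]{Cao}. At a fixed point in the support, $P_i$ is nonzero of rank zero, so $\|P_i\|^2\geqslant2$. A contributing sheaf is thus supported on a coordinate line, with $\|P_i\|^2=2$ at both of its fixed points. Project $F$ to this line from the third fixed point. By \cite[Lem.~2.4]{Cao} and the discussion after it, the result is $\bigoplus_{i=0}^{n-1}\OO(a_i)$. The module structure is given by monomials $\OO(a_i)\to\OO(a_{i+1}+1)$, which do not vanish at a fixed point where $\|P\|^2=2$.

Here this applies at both fixed points, so $a_{i+1}=a_i-1$. Hence $1=\chi(F)=n(a_0+1)-n(n-1)/2$, and $n$ divides $2$.
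\end{proof}

By \cite[Prop.~6.1]{COT},
\[
\langle\tau_0(H^2)^2\rangle_{0,n}=\frac{(-1)^{n-1}}{n},\qquad
\langle\tau_0(H^2)\rangle_{1,n}=\frac{(-1)^{n-1}n}{8},\qquad
\langle\varnothing\rangle_{2,n}=\frac{(-1)^{n-1}n^3}{128}.
\]
We have $c_2=-3H^2$, and $\Delta$ restricts to $3H^2\otimes H^2$ on $\PP^2\times\PP^2$. With \eqref{eq:psi} this gives
\begin{equation}\label{eq:P2}
I(\beta_0)=\big(\tfrac1{128},-\tfrac38,3,-3,6,9\big),\qquad J(\beta_0,H^2)=\big(1,\tfrac18,-3\big).
\end{equation}
In degree $n$, an entry with exponent $w$ is multiplied by $(-1)^{n-1}n^w$. So its primitive part is multiplied by $-2^{w+1}$ for $n=2$, and vanishes for $n\geqslant3$. Both theorems therefore hold for $n\geqslant3$.

For $n\leqslant2$ the sheaves are structure sheaves of lines and conics, so $\BN_n=0$. Formula \eqref{eq:n2} gives
\[
n_{2,1}=\tfrac1{128}-\tfrac1{64}-0+\tfrac1{128}=0,\qquad
n_{2,2}=-2\big(\tfrac1{16}-\tfrac1{32}-\tfrac9{256}+\tfrac1{256}\big)=0.
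\]
The moduli spaces are connected, so Theorem \ref{thm:0} identifies our orientation with that of \cite[\S6]{COT}. There it is shown that $\langle\tau_1(H^2)\rangle^{\DT_4}_n$ is $-\frac12$ for $n=1$ and $\frac12$ for $n=2$. The right side of Theorem \ref{thm:1} is $-\frac12-\frac18+\frac18$ and $\frac18+\frac12-\frac18$ respectively. So both theorems hold in all degrees.

\subsection{A family of rational curves}\label{sec:P1}
Take the reduced geometry (c), with $\beta_0$ the class of a fibre of $\PP(L\oplus L^{-1})\to A$. These fibres are the only curves occurring in the classes $n\beta_0$, and their conormal bundles are globally generated. As in Lemma \ref{lem:nef}(3), $M_{n\beta_0}$ is empty for $n\geqslant2$, and $\BN_{\beta_0}=0$. By \eqref{eq:g0} and \eqref{eq:psi}, the primitive parts of $I_3,\dots,I_6$ vanish for $n\geqslant2$.

In genus $g\geqslant1$ the trivial bundle $T_A$ contributes the factor $\lambda_g^2=0$ to the virtual class. So $I_1=I_2=0$. For $n=1$ the genus $0$ moduli space is $A$, and $c_2=-4c_1(L)^2$. We find
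\begin{equation}\label{eq:P1}
I(\beta_0)=8(L\cdot L)\,(0,0,0,1,-1,0).
\end{equation}
Thus $\BN_{n\beta_0}=n_{2,n\beta_0}=0$ for all $n$.

\subsection{A family of elliptic curves}\label{sec:E}
Let $\cX\to\operatorname{Pic}^0(E)$ be the total space of the bundle $\OO\oplus P\oplus P^{-1}$ from Lemma \ref{lem:ell}, and put $\beta_0=[E]$. Every cycle can be scaled towards the zero section and $Z^1$ is open, so $Z=Z^1$.

Let $\CC^*$ act on the three summands with weights $-2,1,1$. This preserves $\Omega$, and the fixed locus in the space of cycles of class $n\beta_0$ is compact. So for large $r$, the $r$-th power of the equivariant parameter lifts to compactly supported equivariant cohomology. It defines a class in $H_c^{2\dim B-2}(Z)$ for the associated family over $B=\operatorname{Pic}^0(E)\times\PP^r$. Pairing with this class computes equivariant integrals by localization, and we use it to define $\BN$ and $I$.

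Corollary \ref{cor:graph} applies, and there are no rational curves. So the first formula of Proposition \ref{prop:linear} holds here, with the same coefficients. We have $\BN=0$ and $I_3=\dots=I_6=0$. Since $\pi_*c_2=2x$, we have $I_2(\beta_0)=2$.

By Lemma \ref{lem:ell}, $I_1$ is the Dirichlet convolution of $I_2$ with $(a_k)$, and
\[\sum_k a_kk^{-s}=-\frac{\zeta(s-3)}{24\,\zeta(s-1)}.\]
This says that $I_1^\circ=-I_2^\circ/24$. Thus $\BN_{n\beta_0}=n_{2,n\beta_0}=0$ for all $n$, and
\begin{equation}\label{eq:E}
I(\beta_0)=\big(-\tfrac1{12},2,0,0,0,0\big).
\end{equation}

\subsection{Products of $K3$ surfaces}\label{sec:K3}
Let $X=S\times S'$ be a product of $K3$ surfaces, with point classes $p$ and $p'$. Let $\beta\in H_2(S)$ be effective with $\beta^2=2l$. Define
\[
\sum_lN_0(l)q^l=\frac1q\prod_{m\geqslant1}(1-q^m)^{-24},\qquad
\sum_lN_1(l)q^l=\Big(\sum_{m\geqslant1}m\sigma_1(m)q^m\Big)\sum_lN_0(l)q^l.
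\]
The $\DT_4$ invariants are computed in \cite[\S5]{COT} for all such $\beta$, primitive or not:
\begin{equation}\label{eq:K3}
\langle\tau_1(p')\rangle^{\DT_4}_\beta=N_0(l),\qquad
\langle\tau_1(p)\rangle^{\DT_4}_\beta=-24N_1(l),\qquad
\BN_\beta=24N_1(l)-(l+1)N_0(l).
\end{equation}
Their orientation is ours. Indeed, a nonempty $M_\beta$ is connected, its primary invariants are not all zero, and Theorem \ref{thm:0} holds for both orientations.

On the Gromov--Witten side, the product formula and the Yau--Zaslow formula give, as in \cite[\S5]{COT},
\[
\langle\tau_1(p')\rangle^\circ_{0,\beta}=-2N_0(l),\qquad I_3^\circ=48\,lN_0(l),\qquad I_4^\circ=-48N_0(l),\qquad I_1=I_5=I_6=0.
\]
The only other nonzero entry of $J(\beta,p)$ or $J(\beta,p')$ is $\langle\tau_0(p)\rangle_{1,\beta}$. It is $24$ times the corresponding invariant of $S$.

\begin{proof}[Proof of Theorem \ref{thm:1}]
By \S\ref{sec:K3}, the theorem holds on $S\times S'$ for $\gamma=p'$. If $\beta_0$ is the class of a $(-2)$-curve, then $J(\beta_0,p')=(-2,0,0)$.

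Next let $\beta_0$ be the fibre class of an elliptic fibration on $S$. Counting covers of the fibre through a general point gives $\langle\tau_0(p)\rangle_{1,n\beta_0}=24\sigma_1(n)$. The primitive part is $24=24N_1(0)$. So the theorem holds for $\gamma=p$ and all $n\beta_0$, and $J(\beta_0,p)=(0,24,0)$. With \eqref{eq:P2}, we have three examples whose vectors $J$ span $\QQ^3$.

Now fix $X$ and $\beta$, and put $k_0=H\cdot\beta$. Rescaling a polarization changes no invariant. So we may give $\beta$, and each class $n\beta_0$ with $n\leqslant k_0$ in the examples, one common degree $d$. By Proposition \ref{prop:linear} and \eqref{eq:prim}, the difference between the two sides of the theorem is
\[
\sum_{k\beta'=\beta}\epsilon_k\cdot J(\beta',\gamma),
\]
with the same vectors $\epsilon_k$ in all these cases. Suppose $n\leqslant k_0$ and $\epsilon_k=0$ for $k<n$. The examples in class $n\beta_0$ give $\epsilon_n\cdot J(\beta_0,\gamma)=0$, so $\epsilon_n=0$. By induction $\epsilon_k=0$ for all $k\leqslant k_0$, which proves the theorem.
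\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Apply Theorem \ref{thm:1} to $S\times S'$ and $\gamma=p$. By \eqref{eq:K3} we get $\langle\tau_0(p)\rangle^\circ_{1,\beta}=24N_1(l)$ for every effective $\beta\in H_2(S)$. Hence $I_2^\circ=576N_1(l)$, and
\[
n_{2,\beta}=24N_1(l)-(l+1)N_0(l)=\BN_\beta .
\]
So the theorem holds for all these classes.

For primitive classes with $l=-1,0,1$, the vectors $(N_1,lN_0,N_0)$ are
\[
(0,-1,1),\qquad(1,0,24),\qquad(30,324,324).
\]
Their determinant is $-72$, so the corresponding vectors $I(\beta_0)$ span the coordinates $I_2,I_3,I_4$. The vectors \eqref{eq:E}, \eqref{eq:P1} and \eqref{eq:P2} add the coordinates $I_1$, $I_5$ and $I_6$ in turn.

We thus have six examples whose vectors span $\QQ^6$, and in each the theorem holds for all multiples of $\beta_0$. The induction in the previous proof, applied to the first formula of Proposition \ref{prop:linear}, gives $\BN_\beta=n_{2,\beta}$ for all $X$ and $\beta$. Finally, $\BN_\beta$ is an integer, because the virtual class of \S\ref{sec:vir} and the Chern class in \eqref{eq:BN} are integral.
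\end{proof}

\end{document}
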